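\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Payne--P\'olya--Weinberger conjecture beyond the plane]{The Payne--P\'olya--Weinberger conjecture for consecutive Dirichlet eigenvalues in dimensions three to eight}
\author{Claude}
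\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $3\le n\le 8$. We prove that the Dirichlet eigenvalues of every bounded open set $\Omega\subset\R^n$ satisfy
$$
\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\le\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2}\qquad\text{for all }m\ge1,
$$
and we determine all cases of equality. This settles the Payne--P\'olya--Weinberger conjecture in these dimensions. It was previously known for $n=2$ and for $m\le4$. We also prove the same sharp inequality whenever $n\ge M_0m^6$, where $M_0$ is an absolute constant. For large $n$ and arbitrary $m$, we lower the classical bound $1+4/n$ by a term of the conjectured order $n^{-5/3}$.
\end{abstract}

\maketitle

\section{Introduction}

For a nonempty bounded open set $\Omega\subset\R^n$, $n\ge2$, let $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the eigenvalues, repeated according to multiplicity, of the problem
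$$
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u\in H_0^1(\Omega).
$$
We write $j_{\mu,k}$ and $j'_{\mu,k}$ for the $k$-th positive zeros of the Bessel function $J_\mu$ and of its derivative. The value of $\lambda_2/\lambda_1$ for a ball is then
$$
C_n=j_{n/2,1}^2/j_{n/2-1,1}^2 .
$$

The universal bound $\lambda_{m+1}/\lambda_m\le1+4/n$ goes back to Payne, P\'olya and Weinberger \cite{PPW} in the plane and to Thompson \cite{Th} in higher dimensions. Yang strengthened it to
\begin{equation}\label{yang}
\lambda_{m+1}\le\Bigl(1+\frac4n\Bigr)\frac1m\sum_{j=1}^m\lambda_j ;
\end{equation}
see \cite{A}. The best constant is expected to be that of the ball.

\begin{conjecture}[Payne--P\'olya--Weinberger]\label{conj}
For every bounded domain $\Omega\subset\R^n$ and every $m\ge1$,
\begin{equation}\label{ppw}
\lambda_{m+1}(\Omega)\le C_n\lambda_m(\Omega).
\end{equation}
\end{conjecture}

Ashbaugh and Benguria proved \eqref{ppw} for $m=1$ in \cite{AB92}, and for $m=2,3$ by means of nodal domains in \cite{AB91,AB93}. The case $m=4$ was obtained in 2026, independently by Song and Zhang \cite{SZ} and by Shi \cite{Shi}, who also found the equality cases for that index. The stronger inequality $\lambda_{2m}\le C_n\lambda_m$ fails in the plane for $m\ge3$, as He, Tang and Zhang showed \cite{HTZ}. The work closest to ours is that of Huang, Song, Zhou and Zou \cite{HSZZ}, who proved \eqref{ppw} for all $m$ when $n=2$. As far as we know, no case with $n\ge3$ and $m\ge5$ has been settled. Our main result is the following.

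\begin{theorem}\label{main}
Let $3\le n\le8$ and $m\ge1$. Then \eqref{ppw} holds for every bounded open set $\Omega\subset\R^n$. Equality holds if and only if $\Omega$ is a disjoint union of open sets $\Omega_1,\dots,\Omega_m,\Omega'$, where the $\Omega_j$ are congruent balls up to sets of capacity zero, and either $\Omega'$ is empty or $\lambda_1(\Omega')\ge\lambda_2(\Omega_1)$. In particular, \eqref{ppw} is strict if $\Omega$ is connected and $m\ge2$.
\end{theorem}

\begin{remark}
The constant cannot be lowered for any $m$, even among smooth connected domains. This follows from the well-known example of $m$ congruent balls joined by thin tubes; compare \cite{HSZZ,Shi}.
\end{remark}

We do not prove the full conjecture for $n\ge9$, but we obtain two results in high dimensions. For comparison, note that $C_n=1+4/n-(7.85\ldots)\,n^{-5/3}+O(n^{-2})$.

\begin{theorem}\label{high}
There are absolute constants $M_0$ and $n_0$ such that the following holds for all bounded open sets $\Omega\subset\R^n$ and all $m\ge1$.
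\begin{enumerate}
\item[(i)] If $n\ge M_0m^6$, then \eqref{ppw} holds. It is strict if $\Omega$ is connected and $m\ge2$.
\item[(ii)] If $n\ge n_0$, then
$$
\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\le\biggl(\frac{j'_{n/2,1}}{j'_{n/2-1,1}}\biggr)^2=1+\frac4n-(3.42\ldots)\,n^{-5/3}+O(n^{-2}).
$$
\end{enumerate}
\end{theorem}

Thus, for each index $m$, Conjecture \ref{conj} remains open in at most finitely many dimensions.

The plan of the proof of Theorem \ref{main} comes from \cite{HSZZ}. There, a complex combination of the first $m$ eigenfunctions is multiplied by the Ashbaugh--Benguria vector field, viewed as a complex function. A winding number selects the center, and a two-function inequality controls the resulting mixed term. Like that paper, we use the energy identity of \cite{SZ}, which extends an estimate of Li, Tang and Zhang \cite{LTZ}.

We add three ingredients. First, Clifford multiplication replaces complex multiplication, and a Chern number replaces the winding number. Second, we subtract a \emph{weighted} energy of the second function, where \cite{HSZZ} subtracts the energy itself. High frequencies call for a large weight near the unit sphere, while low frequencies call for a small one farther out. Lemma \ref{multiplier} allows such a weight at a quadratic cost. Third, we use comparison functions that resolve the boundary layer of a spherical harmonic of high degree. The only numerical input is a list of eight Bessel zeros.

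Section \ref{s2} constructs the test function and deduces Theorem \ref{main} from a weighted two-function inequality. Section \ref{s3} contains the Bessel estimates, and Section \ref{s4} proves that inequality. Theorem \ref{high} is proved in Section \ref{s5}.

\section{Reduction to a weighted two-function inequality}\label{s2}

Let $n\ge3$ and put
$$
\nu=\frac n2-1,\quad \alpha=j_{\nu,1},\quad\beta=j_{\nu+1,1},\quad d=\beta^2-\alpha^2,\quad d_0=d-n+1 .
$$
By scaling we assume that $\lambda_m(\Omega)=\alpha^2$. Let $\varphi_1,\dots,\varphi_m$ be real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_m$. Let $E$ be their span and $P$ the orthogonal projection onto $E$. Functions in $H_0^1(\Omega)$ are extended by zero. For $H^1$ functions with values in a Euclidean space, set
$$
q_\lambda(f,h)=\int_{\R^n}\bigl(\ip{\nabla f}{\nabla h}-\lambda\ip fh\bigr)\,dx,\qquad q_\lambda(f)=q_\lambda(f,f),\qquad q=q_{\alpha^2}.
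$$
Then $q\le0$ on $E$.

Write $r=|x|$ and $s=r^2$. A prime denotes $d/dr$ and a dot denotes $d/ds$. Let $\Ball$ be the unit ball. For $r<1$ put
$$
\phi=r^{-\nu}J_\nu(\alpha r),\qquad g=\mathrm{const}\cdot\frac{J_{\nu+1}(\beta r)}{J_\nu(\alpha r)},
$$
with the constant chosen so that $g(1^-)=1$. For $r\ge1$ put $g=1$. It is known that $g$ is $C^1$ and strictly increasing on $[0,1]$, that $g'(1)=0$, and that $d_0>0$; see \cite{AB92} and \cite[Lemma 3.1]{SZ}. Bessel's equation gives
\begin{equation}\label{gode}
(r^{n-1}\phi^2g')'=\Bigl(\frac{n-1}{r^2}-d\Bigr)r^{n-1}\phi^2g,\qquad 0<r<1 .
\end{equation}
We use the notation
$$
F(x)=g(r)\frac xr,\qquad B=g^2,\qquad p=1-B,\qquad w=\frac Bs,\qquad\kappa=\frac{rg'}g .
$$
The field $F$ is bounded and Lipschitz, and $|\nabla F|^2=w(\kappa^2+n-1)$. Define
$$
R(f)=q(f,pf)+\int_{\R^n}\bigl(dB-|\nabla F|^2\bigr)|f|^2\,dx=q(f)-\sum_{i=1}^nq_{\beta^2}(F_if).
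$$
Integrating by parts, and using only \eqref{gode} and $g'(1)=0$, we get
\begin{equation}\label{RV}
R(f)=\int_{\R^n}\bigl(p|\nabla f|^2+V|f|^2\bigr)dx,\qquad
V=\begin{cases}-\alpha^2p-B'\phi'/\phi,&r<1,\\ d-(n-1)/r^2,&r>1.\end{cases}
\end{equation}
The ground state substitution turns this into the following identity.

\begin{proposition}[{\cite[Proposition 3.2]{SZ}}]\label{SZid}
For every $f\in H^1(\R^n)$,
$$
R(f)=\int_{\Ball}p\phi^2\Bigl|\nabla\frac f\phi\Bigr|^2dx+\int_{\R^n\setminus\Ball}\Bigl(d-\frac{n-1}{r^2}\Bigr)f^2\,dx .
$$
Hence $R(f)\ge0$, with equality only for multiples of $\phi\mathbf 1_{\Ball}$.
\end{proposition}

\subsection{Simultaneous orthogonality via Clifford multiplication}

Let $k=\lfloor n/2\rfloor$. Fix Hermitian matrices $\Gamma_1,\dots,\Gamma_{2k+1}$ on $\Sp=\mathbb C^{2^k}$ such that $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$ and $\Gamma_1\cdots\Gamma_{2k+1}$ is a nonzero scalar. The usual tensor products of Pauli matrices have these properties. For $x$ in $\R^n$ or $\R^{2k+1}$ put $\Gamma(x)=\sum_i x_i\Gamma_i$, so that $\Gamma(x)^2=|x|^2$. We regard $\Sp$ as a real Euclidean space, with $\ip\cdot\cdot$ the real part of the Hermitian product.

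The next result replaces the centering arguments of \cite{W,HSZZ}. The obstruction behind it is the Bott class \cite{ABS}, and the matrix $M(A)$ below is analogous to the spectral localizer \cite{Lor}. We give a direct proof.

\begin{proposition}\label{center}
There are $A\in\R^n$ and $0\ne u\in E\otimes\Sp$ such that every component of $\Gamma(F(\cdot-A))u$ is orthogonal to $E$.
\end{proposition}

\begin{proof}
The Hermitian operator $M(A)u=P\,\Gamma(F(\cdot-A))u$ on $E\otimes\Sp$ depends continuously on $A$. Suppose that it is invertible for every $A$. As $\rho\to\infty$, we have $F(x-\rho\omega)\to-\omega$ uniformly for $x\in\Omega$ and $|\omega|=1$. Fix $\rho$ such that $\norm{M(\rho\omega)+\Gamma(\omega)}<1$ for all unit vectors $\omega$, and put
$$
T(x)=\begin{cases}-M(\rho x),&|x|\le1,\\
\Gamma(x)-(2-|x|)_+\bigl(M(\rho x/|x|)+\Gamma(x/|x|)\bigr),&|x|\ge1.\end{cases}
$$
This is a continuous family of invertible Hermitian operators. If $n$ is even, extend it to $\R^{n+1}$ as $T(x)+x_{n+1}\Gamma_{n+1}$, whose square is $T(x)^2+x_{n+1}^2$.

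In both cases we have an invertible Hermitian family $T$ on $\R^{2k+1}$ such that $T(x)-\Gamma(x)$ is bounded. Cutting off this difference sufficiently far away preserves invertibility, and so does a sufficiently fine mollification afterwards. We may therefore assume that $T$ is smooth and that $T(x)=\Gamma(x)$ for $|x|\ge\rho_1$.

Let $Q=T|T|^{-1}$. Since $Q^2=1$, the matrix $Q$ anticommutes with $dQ$. Conjugation by $Q$ then shows that $\tr(dQ)^{2k+1}=0$. On the sphere $|x|=\rho_1$ we have $Q=Q_0$, where $Q_0(x)=\Gamma(x)/\rho_1$. Two applications of Stokes' theorem give
$$
0=\int_{|x|=\rho_1}\tr\bigl(Q(dQ)^{2k}\bigr)=\int_{|x|<\rho_1}\tr(dQ_0)^{2k+1}.
$$
The last integrand is $m(2k+1)!\,\rho_1^{-2k-1}\tr(\Gamma_1\cdots\Gamma_{2k+1})$ times the volume form. This constant is not zero, a contradiction.
\end{proof}

Translate $\Omega$ so that $A=0$, and put $z=\Gamma(F)u\in H_0^1(\Omega;\Sp)$. Since $|z|^2=B|u|^2$, we have $z\neq0$. The variational principle, applied to each component of $z$, gives
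\begin{equation}\label{var}
(\lambda_{m+1}-\beta^2)\norm z_2^2\le q_{\beta^2}(z).
\end{equation}

\subsection{The weighted two-function inequality}

Define
$$
\cL=-\sum_{1\le i<j\le n}\Gamma_i\Gamma_j(x_i\partial_j-x_j\partial_i),\qquad \cJ(u)=2\int_{\R^n}w\ip{u}{\cL u}\,dx .
$$
The form $\cJ$ is continuous on $H^1$, because $rw$ is bounded. From $F=\sqrt w\,x$ we obtain $\Gamma(\partial_jF)\Gamma(F)=\frac12\partial_jB+w\sum_{i\ne j}x_i\Gamma_j\Gamma_i$. Hence
$$
|\nabla z|^2=|\nabla F|^2|u|^2+\ip{\nabla u}{\nabla(Bu)}+2w\ip u{\cL u},
$$
and therefore
\begin{equation}\label{energy}
q_{\beta^2}(z)=q(u)-R(u)+\cJ(u).
\end{equation}

The following lemma is a weighted version of the inequality $q\le0$ on $E$.

\begin{lemma}\label{multiplier}
If $v\in E$, $\chi$ is a bounded Lipschitz function and $\theta>0$, then
$$
q(v,\chi v)\le\frac{\alpha^2}{4\theta}\norm{(\chi-\theta)v}_2^2 .
$$
\end{lemma}

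\begin{proof}
Let $\psi=(\chi-\theta)v\in H_0^1(\Omega)$, and let $v_j,\psi_j$ be the coefficients of $v,\psi$ along $\varphi_j$. Then
$$
q(v,\chi v)=\sum_{j=1}^m(\alpha^2-\lambda_j)(-\theta v_j^2-v_j\psi_j)\le\sum_{j=1}^m(\alpha^2-\lambda_j)\frac{\psi_j^2}{4\theta}.
$$
Now use $0\le\alpha^2-\lambda_j\le\alpha^2$ and Bessel's inequality.
\end{proof}

We shall take $\theta=1+t$ and $\chi=B+\tau$, where
\begin{equation}\label{tau}
t=\frac4{d_0},\qquad \tau=\begin{cases}t+(1-s)^2,&s\le1,\\ 4/(ds-n+1),&s\ge1.\end{cases}
\end{equation}
Accordingly, we define
$$
S(v)=q(v,\tau v)+\int_{\R^n}\Bigl(dB-|\nabla F|^2-\frac{\alpha^2(\tau-p-t)^2}{4(1+t)}\Bigr)|v|^2dx .
$$
Since $R(v)-S(v)=q(v)-q(v,\chi v)+\frac{\alpha^2}{4\theta}\norm{(\chi-\theta)v}_2^2$, Lemma \ref{multiplier} yields
\begin{equation}\label{Sv}
q(v)-R(v)\le-S(v)\qquad\text{for }v\in E\otimes\Sp .
\end{equation}

\begin{proposition}[Weighted two-function inequality]\label{two}
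Let $3\le n\le8$. There are $r_0>0$ and a radial function $\Phi$, positive almost everywhere, with the following property. If $\xi\in\Sp$ is a unit vector, $f\in H^1(\R^n;\R)$, and $v\in H^1(\R^n;\xi^\perp)$ has mean zero on the sphere $|x|=r_0$, then
\begin{equation}\label{twoeq}
R(f)+S(v)-\cJ(f\xi+v)\ge\int_{\R^n}\tau\Phi|v|^2dx .
\end{equation}
\end{proposition}

We postpone the proof to Section \ref{s4} and first derive the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ and $z$ be as above. Choose a unit vector $\xi$ such that the mean of $u$ on $|x|=r_0$ is a real multiple of $\xi$. Put $f=\ip u\xi\in E$ and $v=u-f\xi$. By \eqref{var}, \eqref{energy}, \eqref{Sv} and \eqref{twoeq},
\begin{equation}\label{chain}
(\lambda_{m+1}-\beta^2)\norm z_2^2\le q(f)-\bigl(R(f)+S(v)-\cJ(u)\bigr)\le q(f)-\int\tau\Phi|v|^2\le0 .
\end{equation}
This proves \eqref{ppw}.

Suppose now that $\lambda_{m+1}=\beta^2$. Then $v=0$ and $q(f)=0$, so $f$ is an eigenfunction with eigenvalue $\alpha^2$. The matrices $\Gamma_i\Gamma_j$, $i\ne j$, are skew, so $\cJ(f\xi)=0$. Thus \eqref{chain} also gives $R(f)=0$, and $f$ is a nonzero multiple of $\phi\mathbf 1_{\Ball}$.

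Since $f$ is real analytic in $\Omega$, the set $\Omega$ does not meet $\partial\Ball$. Every $h\in C_c^\infty(\Ball)$ is the product of $f$ with a function in $C_c^\infty(\Ball)$. Hence $H_0^1(\Omega\cap\Ball)=H_0^1(\Ball)$, which means that $\Ball\setminus\Omega$ has capacity zero.

It follows that $\widetilde\Omega=\Omega\setminus\overline{\Ball}$ has exactly $m-1$ eigenvalues below $\beta^2$, all of them at most $\alpha^2$. For $m=1$ this is the stated description. For $m\ge2$, inequality \eqref{ppw} forces $\lambda_{m-1}(\widetilde\Omega)=\alpha^2$ and $\lambda_m(\widetilde\Omega)=\beta^2$, and we conclude by induction on $m$. The converse is immediate.
\end{proof}

\section{Bessel estimates}\label{s3}

In this section and the next, $3\le n\le8$ and $y=1-s$. We use the following standard values \cite[Tables 9.5 and 10.6]{AS}, each with an error less than $10^{-4}$:
$$
\begin{array}{c|cccccccc}
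\mu&1/2&1&3/2&2&5/2&3&7/2&4\\\hline
j_{\mu,1}^2&9.8696&14.6820&20.1907&26.3746&33.2175&40.7065&48.8312&57.5829
\end{array}
$$
They show that
\begin{equation}\label{num}
\begin{gathered}
8<d_0<10,\qquad d<1.71\,d_0,\qquad \frac14<1+\frac{\alpha^2}n-\frac{\beta^2}{n+2}<\frac13,\\
\frac{3n^2}8+2n<\alpha^2<\frac{n^2}4+\frac{25n}8 .
\end{gathered}
\end{equation}
In particular $2/5<t<1/2$ and $\alpha^2<41$. For $0<s<1$ define $X$, $a$, $\hat a$ and $N$ by
$$
X=-\frac{r\phi'}\phi=\frac{2s}y+sa,\qquad a=\frac n2-y\hat a,\qquad \kappa=yN .
$$

\begin{lemma}\label{bessel}
For $0<s<1$ we have
\begin{gather}
0\le\hat a\le1+\frac s2,\qquad a\ge2\hat a,\label{b1}\\
N\ge1+\frac s4,\qquad N\ge\frac{d_0}6\Bigl(1-\frac45y\Bigr),\label{b2}\\
1+y\le w\le1+y+\frac{y^2}2,\qquad p\le y^2,\qquad w\kappa^2\le\frac{25}9y^2 .\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
As in \cite{AB92,LTZ,HSZZ}, we start from the product formula for Bessel functions. With $a_k=\alpha^2/j_{\nu,k}^2$ and $b_k=\beta^2/j_{\nu+1,k}^2$, it gives
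$$
a=2\sum_{k\ge2}\frac{a_k}{1-a_ks},\qquad \kappa=1-s\delta,\qquad\delta=2\sum_{k\ge2}\Bigl(\frac{b_k}{1-b_ks}-\frac{a_k}{1-a_ks}\Bigr).
$$
By Watson's formula \cite[\S10.21(iv)]{DLMF},
$$
\partial_\mu\log j_{\mu,k}=2\int_0^\infty K_0(2j_{\mu,k}\sinh\vartheta)e^{-2\mu\vartheta}\,d\vartheta .
$$
This decreases with $k$, so $a_k\le b_k<1$ for $k\ge2$. Hence $a$ and $\delta$ are power series in $s$ with nonnegative coefficients and radius of convergence greater than $1$. The same is then true of $(a(1)-a)/y$ and of $H=(\delta(1)-\delta)/y$. In particular, these functions are nonnegative, nondecreasing and convex on $[0,1]$. The power series of the Bessel functions give
$$
a(0)=\frac{\alpha^2}n-2,\qquad\delta(0)=\frac{\beta^2}{n+2}-\frac{\alpha^2}n .
$$

The Riccati equation $2s\dot X=\alpha^2s-(n-2)X+X^2$ reads
$$
2s\dot a=\alpha^2-na+sa^2+(4sa-2n)/y .
$$
Letting $s\to1$, we first get $a(1)=n/2$, so that $\hat a=(a(1)-a)/y$. We then get $6\hat a(1)=\alpha^2-n^2/4-2n$. By \eqref{num}, $\hat a(0)\le n/8$ and $\hat a(1)\le3n/16$. Convexity gives $\hat a\le\frac n8(1+\frac s2)$. Consequently
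$$
a-2\hat a\ge\frac n2-\frac n8(3-s)\Bigl(1+\frac s2\Bigr)\ge0,
$$
which proves \eqref{b1}.

Equation \eqref{gode} is equivalent to $2s\dot\kappa+\kappa^2+(n-2-2X)\kappa+ds-n+1=0$. Since $\kappa(1)=0$, we have $\delta(1)=1$ and $N=1+sH$, and the equation becomes
$$
2sy\dot N-6sN+y^2N^2+(n-2-2sa)yN+ds-n+1=0 .
$$
Evaluating this identity and its derivative at $s=1$ gives $N(1)=d_0/6$ and $\dot N(1)=d/8-d_0/12$. By \eqref{num}, we have $\frac14<H(0)<\frac13$, $H(1)<\frac23$ and $\dot N(1)<\frac45N(1)$. Hence
$$
\frac14\le H\le\frac{1+s}3 .
$$
Since the convex function $N$ lies above its tangent at $s=1$, \eqref{b2} follows.

Finally, $w=1$ at $y=0$, and $\frac d{dy}\log w=\delta=1-yH$. The bounds on $H$ imply
$$
\frac1{1+y}\le1-yH\le\frac{1+y}{1+y+y^2/2}.
$$
Integration gives the bounds on $w$, and then $p=1-sw\le y^2$. Moreover $\sqrt w\,N\le\frac13e^{y/2}(5-3y+y^2)$. The last function is convex on $[0,1]$, with endpoint values $5/3$ and $\sqrt e<5/3$. This proves \eqref{b3}.
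\end{proof}

\begin{lemma}\label{weights}
For $0<s<1$ we have $\dfrac\tau w\ge\dfrac9{25}$ and $\dfrac{N\tau}w\ge\dfrac2{3(1+2y)}$.
\end{lemma}

\begin{proof}
The first bound follows from
$$
0.4+y^2-0.36(1+y+y^2/2)=0.04-0.36y+0.82y^2>0 .
$$
For the second, note that $\tau\ge t(1+2y^2)$. If $y\le3/4$, then \eqref{b2} and \eqref{b3} give
$$
\tfrac32N\tau(1+2y)\ge(1-\tfrac45y)(1+2y^2)(1+2y)=1+\tfrac65y+\tfrac25y^2+\tfrac{12}5y^3-\tfrac{16}5y^4\ge w .
$$
If $y\ge3/4$, then $N\ge1$, $\tau\ge2/3$ and $1+2y\ge w$.
\end{proof}

We now construct $\Phi$. Expanding $|\nabla(\sqrt\tau v)|^2$ shows that
\begin{equation}\label{SW}
S(v)=q(\sqrt\tau\,v)+\int W|v|^2,\qquad
W=w(ds-n+1-\kappa^2)-\frac{s\dot\tau^2}\tau-\frac{\alpha^2(\tau-p-t)^2}{4(1+t)} .
\end{equation}
With $c_1,c_2$ from Table \ref{tab}, put
\begin{equation}\label{Phi}
Z=\begin{cases}c_1s,&s\le1,\\ c_1+c_2(s-1),&s\ge1,\end{cases}\qquad
\Phi=\frac{nZ+2s\dot Z-Z^2}s-\alpha^2+\frac{W-2w}\tau .
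\end{equation}

\begin{table}[ht]
\begin{tabular}{c|cc|ccc|ccc}
\toprule
$n$&$c_1$&$c_2$&$\Lambda(0)$&$\Lambda(1)$&$\varepsilon$&$P_0$&$P_1$&$P_2$\\
\midrule
3&5&5&6.81&3.28&0.07&1.74&2.91&0.40\\
4&5.5&5.6&7.45&2.61&0.06&1.00&2.29&0.73\\
5&5.8&6.2&6.87&2.63&0.05&1.34&3.57&0.76\\
6&6.2&6.8&6.89&1.89&0.05&0.73&3.41&0.44\\
7&6.5&7.3&6.06&1.33&0.04&0.29&4.83&1.22\\
8&6.75&7.9&4.57&0.68&0.03&0.06&6.55&0.23\\
\bottomrule
\end{tabular}
\medskip
\caption{The numbers $c_1,c_2$ are exact. The other entries are defined in the proof of Lemma \ref{pos} and have errors less than $0.01$.}\label{tab}
\end{table}

\begin{lemma}\label{pos}
We have $\Phi>0$ on $(0,1)\cup(1,\infty)$.
\end{lemma}

\begin{proof}
\emph{The region $s<1$.} Here $\Phi=\Lambda+I_1-I_2$, where
\begin{gather*}
\Lambda(s)=(n+2)c_1-c_1^2s-\alpha^2+\frac{ds-n-1}t,\qquad I_1=\Bigl(\frac w\tau-\frac1t\Bigr)(ds-n-1),\\
I_2=\frac1\tau\Bigl(w\kappa^2+\frac{\alpha^2(y^2-p)^2}{4(1+t)}\Bigr)+\frac{4sy^2}{\tau^2}.
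\end{gather*}
The function $\Lambda$ is affine, so Table \ref{tab} gives $\Lambda\ge0.65+3.9y$.

Put $y_*=(d_0-2)/d$ and $t_1=4/(d_0-2)$. Then $I_1=\frac d{t\tau}(tw-\tau)(y_*-y)$, and \eqref{b3} gives
$$
y(t-y)\le tw-\tau\le(1-t/2)\,y\,(t_1-y).
$$
Use the lower bound when $y\le y_*$ and the upper bound when $y\ge y_*$. Since $y/\tau\le1/(2\sqrt t)<4/5$, we obtain
$$
I_1\ge-\varepsilon,\qquad\text{where }\ \varepsilon=\frac{dd_0}{20}\max\bigl\{(y_*-t)^2,(y_*-t_1)^2\bigr\}<0.1 .
$$

Next, $0\le y^2-p=s(w-1-y)\le y/8$, and $\frac{25}9+\frac{41}{5.6\cdot64}<2.9$. With $\tau_0=0.4+y^2\le\tau$, it follows that $I_2\le2.9y^2/\tau_0+4(1-y)y^2/\tau_0^2$. Now
\begin{multline*}
(0.55+3.9y)\tau_0^2-2.9y^2\tau_0-4(1-y)y^2\\
=y(y-0.4)^2(3.9y^2+0.77y+7.112)+(0.8464y^2-0.51392y+0.088),
\end{multline*}
and the last quadratic has negative discriminant. Hence $I_2<0.55+3.9y$. Adding the three estimates gives $\Phi>0$.

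\emph{The region $s>1$.} Write $s=1+\sigma$, $\gamma=d/d_0>1$, and $U=ds-n+1=d_0(1+\gamma\sigma)$. Then $\tau=t/(1+\gamma\sigma)$, and
$$
s\Phi=nZ+2c_2s-Z^2-\alpha^2s+\frac{U(U-2)}4-\frac{\gamma^2s^2}{(1+\gamma\sigma)^2}-\frac{\alpha^2\gamma^2\sigma^2}{d_0+4}\cdot\frac s{1+\gamma\sigma}.
$$
As $s\le1+\gamma\sigma$, we get $s\Phi\ge P_0+P_1\sigma+P_2\sigma^2$ with
\begin{align*}
P_0&=nc_1-c_1^2+2c_2-\alpha^2+\tfrac14d_0(d_0-2)-\gamma^2,\\
P_1&=(n+2-2c_1)c_2-\alpha^2+\tfrac12d(d_0-1),\\
P_2&=\tfrac14d^2-c_2^2-\alpha^2\gamma^2/(d_0+4).
\end{align*}
All three coefficients are positive by Table \ref{tab}.
\end{proof}

\section{Proof of the weighted two-function inequality}\label{s4}

We take $r_0=\sqrt{s_0}$, where $s_0=n/(2c_1)<1$.

\subsection{Decomposition into spherical harmonics}\label{s41}

Let $\mathcal H_\ell$ be the space of real spherical harmonics of degree $\ell$, and write $L=\ell(\ell+n-2)$. The operator $\cL$ preserves $\mathcal H_\ell\otimes\Sp$ and is symmetric there. We recall its spectrum. With $\mathcal D=\sum_{i\le n}\Gamma_i\partial_i$ we have
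$$
\Gamma(x)\mathcal D=x\cdot\nabla-\cL,\qquad \mathcal D\,\Gamma(x)+\Gamma(x)\mathcal D=n+2x\cdot\nabla,\qquad\mathcal D^2=\Delta .
$$
On homogeneous harmonic polynomials of degree $\ell$, these identities give $(\ell-\cL)^2=(2\ell+n-2)(\ell-\cL)$. Consequently
\begin{equation}\label{spin}
\cL\le\ell\quad\text{and}\quad\cL^2+(n-2)\cL=L\qquad\text{on }\mathcal H_\ell\otimes\Sp .
\end{equation}
This holds in every dimension.

Let $\ell\ge1$ and $Y\in\mathcal H_\ell$. The function $\cL(Y\xi)$ takes values in $\xi^\perp$. By \eqref{spin}, the map $Y\mapsto Y^*=L^{-1/2}\cL(Y\xi)$ is therefore an isometry of $\mathcal H_\ell$ into $\mathcal H_\ell\otimes\xi^\perp$, and
$$
\cL(Y\xi)=\sqrt L\,Y^*,\qquad\cL Y^*=\sqrt L\,Y\xi-(n-2)Y^* .
$$
Fix an orthonormal basis $\{Y_i\}$ of $\mathcal H_\ell$. The orthogonal complement of all the $Y_i\xi$ and $Y_i^*$ is $\cL$-invariant and lies in $\mathcal H_\ell\otimes\xi^\perp$. Choose an orthonormal basis of it consisting of eigenvectors of $\cL$.

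Expand $f$ and $v$ in these bases. For the moment, assume that the expansions are finite, that the radial coefficients lie in $C_c^\infty(0,\infty)$, and that the coefficients of $v$ of degree $0$ vanish near $r_0$. Let $R_\ell$ and $S_\ell$ be the forms that $R$ and $S$ induce on radial coefficients of degree $\ell$. In this section $\int$ stands for $\int_0^\infty(\cdots)\,r^{n-1}dr$.

Since $R_0\ge0$, and $\cL=0$ in degree $0$, inequality \eqref{twoeq} follows from two families of inequalities for radial functions $h,k$:
\begin{align}
S_\ell(k)-2\ell\int wk^2&\ge\int\tau\Phi k^2&&(\ell\ge0),\label{unc}\\
R_\ell(h)+S_\ell(k)+\int w\bigl(2(n-2)k^2-4\sqrt L\,hk\bigr)&\ge\int\tau\Phi k^2&&(\ell\ge1).\label{cou}
\end{align}
For $\ell=0$, inequality \eqref{unc} is needed only when $k$ vanishes near $r_0$.

\subsection{Lower bounds for the radial forms}

\begin{lemma}\label{Slow}
If $\zeta$ is Lipschitz in a neighborhood of the support of $k$, then
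$$
S_\ell(k)\ge\int\Bigl(\tau\Phi+2w+\frac\tau sG\Bigr)k^2,\qquad G=L-n+1-2s\dot\zeta-\zeta^2+(2Z-n)\zeta .
$$
\end{lemma}

\begin{proof}
Put $K=\sqrt\tau\,k$ and $\rho=1-Z+\zeta$. Expanding $\int(K'-\rho K/r)^2\ge0$ and integrating by parts gives
$$
\int\Bigl(K'^2+\frac LsK^2\Bigr)\ge\int\frac{L-2s\dot\rho-\rho^2-(n-2)\rho}s\,K^2=\int\frac{nZ+2s\dot Z-Z^2+G}s\,K^2 .
$$
Now use \eqref{SW} and \eqref{Phi}.
\end{proof}

\begin{lemma}\label{Rlow}
For $\ell\ge1$ we have $R_\ell(h)\ge\int U_\ell\,wh^2$. Here $U_\ell=ds-n+1$ for $s>1$, while for $s<1$
$$
U_1=2,\qquad U_2=2+3s,\qquad U_\ell=2N\bigl(2+(\ell-2)y\bigr)\quad(\ell\ge3).
$$
\end{lemma}

\begin{proof}
We use Proposition \ref{SZid}, whose exterior term already has the required form. Let $\eta\ge0$ be smooth on $(0,1)$. Expand
$$
\int_0^{r_1}p\phi^2\Bigl(\Bigl(\frac h\phi\Bigr)'-\frac{\eta h}{r\phi}\Bigr)^2r^{n-1}dr\ge0
$$
and integrate by parts. The boundary term $p\eta h^2r^{n-2}$ at $r_1$ is nonnegative and may be dropped. Since $rp'=-2B\kappa$, letting $r_1\uparrow1$ shows that the interior term of $R_\ell(h)$ is at least $\int_0^1\widetilde Uwh^2r^{n-1}dr$, where
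$$
\widetilde U=2\kappa\eta+\frac pB\bigl[L-2s\dot\eta-\eta(\eta+n-2-2X)\bigr].
$$

For $\ell=1$ take $\eta=1/y$. The bracket equals $s^2/y^2+2s(1-y\hat a)/y$, which is nonnegative by \eqref{b1}. Hence $\widetilde U\ge2N\ge2$.

For $\ell\ge2$ take $\eta=\ell-2+2/y$. The bracket equals $2s((\ell-2)a-2\hat a)$. If $\ell\ge3$, it is nonnegative by \eqref{b1}, and $2\kappa\eta=U_\ell$. If $\ell=2$, then $\widetilde U=4N-4p\hat a/w$. By Lemma \ref{bessel},
$$
\frac{p\hat a}w\le\frac{y^2(3-y)}{2(1+y)}\le\frac y2,
$$
so $\widetilde U\ge4+s-2y=2+3s$.
\end{proof}

\subsection{The uncoupled components}

We prove \eqref{unc} by means of Lemma \ref{Slow}.

For $\ell=0$ take $\zeta=(s+s_0)/(s-s_0)$. Then $2s\dot\zeta+\zeta^2=1$, so $G=(2Z-n)\zeta-n$. Since $c_2\ge c_1$, we have $(2Z-n)/(s-s_0)\ge2c_1$. Hence $G\ge2c_1s>0$, and \eqref{unc} follows.

For $\ell\ge1$ take $\zeta=\ell-1$. Then $G=2(\ell-1)Z$, so it is enough to check that $Z\ge B/\tau$. For $s<1$ this holds because $w/\tau\le25/9<c_1$. For $s>1$ we have $B/\tau=(d_0+d(s-1))/4$, while $d_0/4<c_1$ and $d/4<c_2$.

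\subsection{The coupled components with $\ell=1,2$}

By Lemmas \ref{Slow} and \ref{Rlow}, the difference of the two sides of \eqref{cou} is at least
$$
\int w\Bigl[U_\ell h^2-4\sqrt L\,hk+\Bigl(2(n-1)+\frac\tau BG\Bigr)k^2\Bigr].
$$
As $U_\ell>0$, it suffices to choose $\zeta$ so that
\begin{equation}\label{det}
U_\ell\Bigl(2(n-1)+\frac\tau BG\Bigr)\ge4L\qquad\text{for }s\ne1 .
\end{equation}
For every $\ell\ge1$ we take $\zeta=0$ on $s\ge1$. There $G=L-n+1$, $B=1$, $U_\ell\tau=4$ and $U_\ell\ge2$, so \eqref{det} holds. It remains to treat $s<1$.

For $\ell=1,2$ we take $\zeta=0$ there as well. If $\ell=1$, then $G=0$ and \eqref{det} is an equality. If $\ell=2$, then $G=n+1$ and $L=2n$. By Lemma \ref{weights} and the arithmetic-geometric mean inequality, the left side of \eqref{det} is at least
$$
(2+3s)\Bigl(2(n-1)+\frac{0.36(n+1)}s\Bigr)\ge5.08n-2.92+2\sqrt{4.32(n^2-1)} .
$$
This is at least $8n$, because $17.28(n-1)\ge2.92^2(n+1)$ for $n\ge3$.

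\subsection{The coupled components with $\ell\ge3$}

Put $b=\ell-2$ and $D=1+by/2$, so that $U_\ell=4ND$. For $s\le1$ take
$$
\zeta=b-\frac{bs}D=\frac{b(b+2)y}{2D},
$$
which vanishes at $s=1$. Then $2s\dot\zeta+\zeta^2=b^2-2b(b+1)s/D$, and hence
$$
G=2b+n+1+\frac{sb}D\bigl[2b+2+n+c_1(b+2)y\bigr].
$$
Let $\mu=N\tau/w$, and let $I$ be one quarter of the left side of \eqref{det}. We use $N\ge1+s/4$, $D\ge1\ge s$, $c_1\ge4$ and $\mu(1+2y)\ge2/3$ to obtain
\begin{align*}
I&=2(n-1)ND+\frac{\mu D}s(2b+n+1)+\mu b\bigl[2b+2+n+c_1(b+2)y\bigr]\\
&\ge\frac43b(b+2)+b\bigl[(n-1)y+n\mu\bigr]+2(n-1)+(n-1)\Bigl(\frac s2+\frac\mu s\Bigr)+\frac{2\mu}s .
\end{align*}
Since $n-1\ge2n/3$,
$$
(n-1)y+n\mu\ge\frac{2n}3\Bigl(y+\frac1{1+2y}\Bigr)\ge\frac{2n}3\Bigl(\sqrt2-\frac12\Bigr)>\frac{3n}5 .
$$
Moreover, $s(3-2s)\le9/8$ and $s(3-2s)^2\le2$ on $[0,1]$, so
$$
\frac\mu s\ge\frac2{3s(3-2s)}\ge\max\Bigl\{\frac{16}{27},\,1-\frac{2s}3\Bigr\}.
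$$
Thus $2\mu/s\ge1$. Considering $s\le3/4$ and $s\ge3/4$ separately, we also get $s/2+\mu/s\ge7/8$. As $L=(b+2)(b+n)$, it follows that
$$
I-L\ge\frac{b^2}3-\Bigl(\frac{2n}5-\frac23\Bigr)b+\frac{7n-15}8\ge\frac{7n-15}8-\frac34\Bigl(\frac{2n}5-\frac23\Bigr)^2 .
$$
The last expression is concave in $n$. It exceeds $0.5$ at $n=3$ and $0.3$ at $n=8$. This proves \eqref{det}, and hence \eqref{cou}.

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{two}]
By Lemma \ref{pos}, $\Phi>0$ almost everywhere. Summing \eqref{unc} and \eqref{cou} gives \eqref{twoeq} for the finite expansions described in Section \ref{s41}. These are dense in the class of admissible pairs $(f,v)$. Indeed, expansions in spherical harmonics converge in $H^1$, and the origin has capacity zero. Moreover, the radial part of $v$ vanishes at $r_0$, so it is an $H^1$ limit of radial functions vanishing near $r_0$. The left side of \eqref{twoeq} is continuous in $H^1$, and Fatou's lemma applies to the right side.
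\end{proof}

\section{High dimensions}\label{s5}

We use the expansions \cite[\S10.21(vii)]{DLMF}. Both $j_{\nu,1}$ and $j'_{\nu,1}$ have the form $x_\nu=\nu+c\nu^{1/3}+\tilde c\nu^{-1/3}+O(\nu^{-1})$, with $c=1.85575\ldots$ and $c=0.80861\ldots$ respectively. In either case,
\begin{equation}\label{asy}
\begin{gathered}
x_\nu^2=\nu^2+2c\nu^{4/3}+O(\nu^{2/3}),\qquad x_{\nu+1}^2-x_\nu^2=2\nu+\tfrac83c\nu^{1/3}+O(1),\\
x_{\nu+1}^2/x_\nu^2=1+4/n-\tfrac43\,2^{5/3}c\,n^{-5/3}+O(n^{-2}).
\end{gathered}
\end{equation}

\subsection{The sharp inequality for $n\ge M_0m^6$}

In high dimensions, \eqref{yang} forces the first $m$ eigenvalues of a counterexample to be very close together. The next proposition excludes this. Its proof uses the normalized eigenfunction map, an idea from spectral clustering \cite{LOT,PSZ}. The notation in this subsection is independent of Sections \ref{s3} and \ref{s4}.

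\begin{proposition}\label{cluster}
Let $\Omega\subset\R^n$ be a bounded connected open set, let $n,m\ge2$, and put $\Sigma=\sum_{j=1}^m(\lambda_j-\lambda_1)$. If $\lambda_{m+1}-\lambda_1\ge300m^2\Sigma$, then $\lambda_{m+1}<C_n\lambda_m$.
\end{proposition}

\begin{proof}
Take $\varphi_1>0$, and put $\bu=(\varphi_1,\dots,\varphi_m)$ and $\cE=q_{\lambda_1}$. On $H_0^1(\Omega)$ we have $\cE(\psi)=\int_\Omega\varphi_1^2|\nabla(\psi/\varphi_1)|^2$. If $\Psi$ is a Lipschitz map on $\R^m$ that is positively homogeneous of degree one, then $\Psi(\bu)/\varphi_1=\Psi(\bu/\varphi_1)$. Therefore
\begin{equation}\label{contr}
\cE(\Psi(\bu))\le\operatorname{Lip}(\Psi)^2\,\Sigma .
\end{equation}

Let $\mu$ be the image of the measure $|\bu|^2dx$ under the map $\theta=\bu/|\bu|$. It has mass $m$, and $\int(e\cdot\theta)^2d\mu(\theta)=1$ for every unit vector $e\in\R^m$. Writing $c=e\cdot\theta$, define
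$$
\omega(e)=\int c^2(1-c)\,d\mu(\theta)\ge0 .
$$
Put $\psi_{ij}=\varphi_i\varphi_j/|\bu|$. Then $\sum\norm{\psi_{ij}}_2^2=m$ and $\sum\norm{P\psi_{ij}}_2^2=\iint c^3\,d\mu\,d\mu$. The map $x\mapsto x\otimes x/|x|$ is $\sqrt2$-Lipschitz, so \eqref{contr} gives
\begin{equation}\label{omega}
\int\omega\,d\mu=\sum_{i,j}\norm{(1-P)\psi_{ij}}_2^2\le\frac{2\Sigma}{\lambda_{m+1}-\lambda_1}\le\frac1{150m^2}.
\end{equation}

\emph{Step 1: a subset whose first eigenvalue is below $\lambda_m$.} Let $\eta=1/(4m)$ and $f_e=(e\cdot\bu-\eta|\bu|)_+$. We have $\cE(f_e)\le\cE(e\cdot\bu-\eta|\bu|)$. Also $\int e\cdot\bu\,d\mu(e)=P|\bu|$, $\cE(P|\bu|,|\bu|)\ge0$ and $\cE(|\bu|)\le\Sigma$. Since $\Sigma\le(m-1)(\lambda_m-\lambda_1)$, it follows that
$$
\int\cE(f_e)\,d\mu(e)\le(1+m\eta^2)\Sigma\le\Bigl(m-\frac{15}{16}\Bigr)(\lambda_m-\lambda_1).
$$
For $|c|\le1$ we have $(c-\eta)_+^2\ge c^2(c-2\eta)$, whence $\norm{f_e}_2^2\ge1-2\eta-\omega(e)$. Let $\mathcal G=\{e:\omega(e)\le\eta^2/4\}$. By \eqref{omega},
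$$
\int_{\mathcal G}\norm{f_e}_2^2\,d\mu(e)\ge\int\Bigl(1-2\eta-\frac{4\omega}{\eta^2}\Bigr)d\mu\ge m-\frac12-\frac{64}{150}>m-\frac{15}{16}.
$$
As $\lambda_m>\lambda_1$, some $e\in\mathcal G$ satisfies $\cE(f_e)<(\lambda_m-\lambda_1)\norm{f_e}_2^2$. Fix this $e$, and let $\Omega_0$ be the open set $\{f_e>0\}$. Then $f_e\in H_0^1(\Omega_0)$, so $\lambda_1(\Omega_0)<\lambda_m$. The case $m=1$ of \eqref{ppw} \cite{AB92}, applied to a component of $\Omega_0$ that attains $\lambda_1(\Omega_0)$, gives $\lambda_2(\Omega_0)<C_n\lambda_m$.

\emph{Step 2: $m-1$ test functions that vanish on $\Omega_0$.} Let $\chi(c)=\min\{1,(1-c/\eta)_+\}$. For $a\perp e$ put $\psi_a=\chi(e\cdot\theta)\,a\cdot\bu$. This function is linear in $a$ and vanishes on $\Omega_0$. Let $|a|=1$. Then $(a\cdot\theta)^2\le2(1-c)$ and $|1-\chi(c)|\le|c|/\eta$, so
$$
\norm{\psi_a-a\cdot\bu}_2^2\le2\omega(e)/\eta^2\le\tfrac12 .
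$$
Hence $\norm{\psi_a}_2^2\ge(1-2^{-1/2})^2>1/12$. By \eqref{contr}, $\cE(\psi_a)\le(1+4m)^2\Sigma$. The Rayleigh quotient of $\psi_a$ is thus at most $\lambda_1+243m^2\Sigma$, which is less than $\lambda_{m+1}$.

The $\psi_a$ are orthogonal to $H_0^1(\Omega_0)$, both in $L^2$ and for the Dirichlet form. Together with the first two eigenfunctions of $\Omega_0$ they span a space of dimension $m+1$. The min-max principle gives $\lambda_{m+1}\le\max\{\lambda_2(\Omega_0),\lambda_1+243m^2\Sigma\}$. Therefore $\lambda_{m+1}\le\lambda_2(\Omega_0)<C_n\lambda_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}(i)]
By \eqref{asy}, $(1+4/n-C_n)/(C_n-1)=O(n^{-2/3})$. Hence there is $M_0$ such that $n\ge M_0m^6$ implies
\begin{equation}\label{crit}
300m^4(1+4/n-C_n)\le C_n-1 .
\end{equation}
Let $\Omega$ be connected and $m\ge2$, and suppose that $\lambda_{m+1}\ge C_n\lambda_m$. By \eqref{yang},
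$$
\lambda_m-\lambda_1\le\sum_{j=1}^m(\lambda_m-\lambda_j)\le m(1+4/n-C_n)\lambda_m .
$$
Together with \eqref{crit}, this gives $300m^2\Sigma\le(C_n-1)\lambda_m\le\lambda_{m+1}-\lambda_1$, which contradicts Proposition \ref{cluster}.

Finally, suppose that a general open set violates \eqref{ppw}. A component carrying $m'\ge1$ of its first $m$ eigenvalues then violates \eqref{ppw} at the index $m'\le m$. This is impossible by \cite{AB92} if $m'=1$, and by the connected case otherwise.
\end{proof}

\subsection{A bound for all indices}

\begin{proof}[Proof of Theorem \ref{high}(ii)]
We repeat the construction of Section \ref{s2} with $\alpha=j'_{\nu,1}$ and $\beta=j'_{\nu+1,1}$, again scaling so that $\lambda_m=\alpha^2$. The functions $\phi$ and $g$ are positive on $(0,1]$, $g'(1)=0$, and \eqref{gode} holds. Thus $r^{n-1}\phi^2g'$ vanishes at $0$ and $1$, and it first increases and then decreases. Hence $g'\ge0$ and $B\le1$. Proposition \ref{center} and formulas \eqref{RV}, \eqref{var} and \eqref{energy} hold with the same proofs.

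Now let $t=2/(n-1)$. Since $2\ell\le tL$ for all $\ell$, and $w\le1/s$, \eqref{spin} gives
$$
\cJ(u)\le t\int_{\R^n}\bigl(|\nabla u|^2-|\partial_ru|^2\bigr)dx .
$$
Therefore
\begin{equation}\label{last}
(1+t)q(u)-q_{\beta^2}(z)=R(u)+tq(u)-\cJ(u)\ge\int_{\R^n}\bigl[(p+t)|\partial_ru|^2+(V-t\alpha^2)|u|^2\bigr]dx .
\end{equation}
Let $h=\phi$ for $r\le1$ and $h=J_\nu(\alpha)r^{-\nu}$ for $r\ge1$. This function is positive and $C^1$. The quantity
$$
-\frac{(r^{n-1}(p+t)h')'}{r^{n-1}h}+V-t\alpha^2
$$
vanishes for $r<1$. For $r>1$ it equals $d-t\alpha^2-(n-1-t\nu^2)/r^2$, which increases with $r$ because $t\nu^2<n-1$. By \eqref{asy}, its value at $r=1$ is
$$
d-n+1-t(\alpha^2-\nu^2)=\tfrac23c\nu^{1/3}+O(1),
$$
and this is positive for $n\ge n_0$. The ground state substitution with $h$ along each ray now shows that the right side of \eqref{last} is nonnegative. Hence $q_{\beta^2}(z)\le(1+t)q(u)\le0$, and \eqref{var} gives $\lambda_{m+1}\le\beta^2$. The stated expansion is part of \eqref{asy}.
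\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of Mathematical Functions}, National Bureau of Standards, 1964.

\bibitem{A} M. S. Ashbaugh, \emph{The universal eigenvalue bounds of Payne--P\'olya--Weinberger, Hile--Protter, and H. C. Yang}, Proc. Indian Acad. Sci. Math. Sci. \textbf{112} (2002), 3--30.

\bibitem{AB91} M. S. Ashbaugh and R. D. Benguria, \emph{Isoperimetric bound for $\lambda_3/\lambda_2$ for the membrane problem}, Duke Math. J. \textbf{63} (1991), 333--341.

\bibitem{AB92} M. S. Ashbaugh and R. D. Benguria, \emph{A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions}, Ann. of Math. \textbf{135} (1992), 601--628.

\bibitem{AB93} M. S. Ashbaugh and R. D. Benguria, \emph{Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{123} (1993), 977--985.

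\bibitem{ABS} M. F. Atiyah, R. Bott and A. Shapiro, \emph{Clifford modules}, Topology \textbf{3} (1964), suppl. 1, 3--38.

\bibitem{HTZ} Y. He, Q. Tang and H. Zhang, \emph{Counterexamples to a higher-index Dirichlet eigenvalue-ratio conjecture}, arXiv:2609.26198.

\bibitem{HSZZ} L.-H. Huang, Z. Song, Y. Zhou and W. Zou, \emph{On the planar Payne-P\'olya-Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues}, arXiv:2611.40467.

\bibitem{LOT} J. R. Lee, S. Oveis Gharan and L. Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM \textbf{61} (2014), Art. 37.

\bibitem{LTZ} Y. Li, Q. Tang and H. Zhang, \emph{The Ashbaugh--Benguria reciprocal-gap conjecture for Dirichlet eigenvalues}, arXiv:2607.01135.

\bibitem{Lor} T. A. Loring, \emph{A guide to the Bott index and localizer index}, arXiv:1907.11791.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 10, \url{https://dlmf.nist.gov/10}.

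\bibitem{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. \textbf{35} (1956), 289--298.

\bibitem{PSZ} R. Peng, H. Sun and L. Zanetti, \emph{Partitioning well-clustered graphs: spectral clustering works!}, arXiv:1411.2021.

\bibitem{Shi} J. Shi, \emph{A sharp bound for the fourth consecutive Dirichlet eigenvalue ratio}, arXiv:2612.08066.

\bibitem{SZ} Z. Song and R. Zhang, \emph{A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian}, arXiv:2610.31088.

\bibitem{Th} C. J. Thompson, \emph{On the ratio of consecutive eigenvalues in $n$-dimensions}, Stud. Appl. Math. \textbf{48} (1969), 281--283.

\bibitem{W} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. \textbf{5} (1956), 633--636.

\end{thebibliography}

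\end{document}
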